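\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{tikz}
\usetikzlibrary{decorations.pathreplacing}
\usepackage{hyperref}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\low}{low}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
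\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Simple connectedness and the modular Serre correspondence]{Simple connectedness and non-emptiness along the modular Serre correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modular Serre correspondence of Jardim and Mu joins a Hilbert scheme to a Gieseker moduli space of rank 2 sheaves through a finite chain of moduli spaces of semistable pairs. We show that, on a complex projective space of any dimension $n\ge2$, every non-empty space of pairs in this chain is connected and simply connected. It follows that the Gieseker moduli spaces of rank 2 sheaves are simply connected. We also find all the walls and decide which chambers are non-empty. In particular, we obtain the complete list of Hilbert polynomials of semistable rank 2 sheaves on $\PP^n$.
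\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Serre correspondence \cite{Ha2,Ha3} attaches a subscheme of codimension 2 to a rank 2 sheaf with a section. Jardim and Mu \cite{JM} turned it into a relation between moduli spaces by varying a stability condition for pairs, as Thaddeus \cite{Th} did on curves and He \cite{He} did on the plane. They proposed to carry the connectedness of the Hilbert scheme \cite{Ha1} across the resulting walls, and they treated a first group of walls on $\PP^3$. The purpose of this paper is to cross all the walls, in every dimension, while keeping track of the fundamental group as well as the connected components.

We work on $\PP^n$ over $\C$, with $n\ge2$, and topological notions refer to the analytic topology. Let $P$ be the Hilbert polynomial of a rank 2 torsion-free sheaf, and let $c\in\mathbb{Z}$ be its first Chern class. A \emph{pair} $(E,s)$ is a torsion-free sheaf $E$ with $P_E=P$ together with a non-zero section $s$. Each $\delta\in\Q[t]_{>0}$ defines a notion of semistability, with a projective moduli space $\cals^\delta(P)$. This space changes only at finitely many values of $\delta$, the \emph{walls}. At a wall $W$, a locus $\cals_W^+$ in the space just above $W$ is exchanged for a locus $\cals_W^-$ in the space just below it.

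Write $W_G$ for the smallest wall and $W_\emptyset$ for the largest one; they may coincide. As in \cite[Main Theorem 1]{JM}, the space of pairs maps to the Gieseker moduli space $\calg(P)$ when $\delta<W_G$. In the chamber just below $W_\emptyset$ it maps to the Hilbert scheme $\calh(\tilde P)$, where
\[
\tilde P(t)=P_\calo(t)+P_\calo(t-c)-P(t-c).
\]
We call a space \emph{1-connected} if it is non-empty, connected and simply connected. Our first main result covers the whole axis in Figure \ref{fig:axis}.

\begin{mthm}[Theorems \ref{thm:pairs} and \ref{thm:gieseker}]\label{main1}
For every $n\ge2$, every $P$ and every $\delta\in\Q[t]_{>0}$, the moduli space $\cals^\delta(P)$ is empty or 1-connected. The same holds for the loci $\cals_W^+$ and $\cals_W^-$ at every wall $W$, and for the Gieseker moduli space $\calg(P)$.
\end{mthm}

\begin{figure}[ht]
\begin{tikzpicture}
\draw[thick,->] (-0.3,0)--(10,0) node[right]{$\delta$};
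\foreach \x/\l in {0/$0$,2.5/$W_G$,5.5/$W$,8.8/$W_\emptyset$}
{\draw (\x,-0.15)--(\x,0.15); \node at (\x,0.45){\l};}
\node at (4,0.45){$\cdots$};
\node at (7.1,0.45){$\cdots$};
\draw[decorate,decoration={brace,amplitude=5pt,mirror,raise=2ex}]
(0,0)--(2.4,0) node[midway,yshift=-2.4em]{\small empty iff $\calg(P)$ is};
\draw[decorate,decoration={brace,amplitude=5pt,mirror,raise=2ex}]
(2.5,0)--(8.8,0) node[midway,yshift=-2.4em]{\small always non-empty};
\end{tikzpicture}
\caption{The moduli spaces $\cals^\delta(P)$.}
\label{fig:axis}
\end{figure}

The connectedness statement in \cite[Main Theorem 2]{JM} concerns the walls on $\PP^3$ that are defined by a planar curve and a 0-dimensional scheme. It assumes that the planar locus of the Hilbert scheme is irreducible. Main Theorem \ref{main1} removes these restrictions and strengthens the conclusion. We do not extend the other part of that theorem, which determines the birational type of those particular wall-crossings. For Gieseker moduli spaces on $\PP^3$, connectedness was proved for $c_2=2$ and certain $c_3$ in \cite{JMT,AJT}, for $(c_1,c_2)=(-1,1)$ in \cite{ABJR}, and for $c_3$ maximal or close to it in \cite{OS,Sc,AJO}.

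\bigskip

The second part of the paper decides when these spaces are non-empty. As in \cite{JM}, a pair is \emph{saturated} if $\coker(s)$ is torsion-free. Subschemes are allowed to be empty unless we say otherwise.

\begin{mthm}[Section \ref{sec:existence}]\label{main2}
\leavevmode
\begin{enumerate}
\item Some $\cals^\delta(P)$ is non-empty if and only if $c\ge1$ and $\calh(\tilde P)\ne\emptyset$. In that case $W_\emptyset=P-2P_\calo$, and $\cals^\delta(P)\neq\emptyset$ exactly when either $W_G\le\delta\le W_\emptyset$, or $\delta<W_G$ and $\calg(P)\ne\emptyset$.
\item Suppose that $c\in\{-1,0\}$. Then $\calg(P)\ne\emptyset$ if and only if $P=2P_\calo$ or
\[
P=P_{\cali_\Lambda}+P_{\cali_Y},
\]
where $\Lambda\subset\PP^n$ is a linear subspace, $Y\subset\PP^n$ is a non-empty subscheme of codimension at least $2$, and $\dim\Lambda-\dim Y\in\{0,1\}$.
\item If $c\ge1$ and $\calg(P)\ne\emptyset$, there is a saturated pair $(E,s)$ with $E$ semistable. It is $\delta$-stable for all $0<\delta<W_\emptyset$.
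\end{enumerate}
\end{mthm}

Item (2) is a rank 2 analogue of Macaulay's description of the Hilbert polynomials of subschemes. On $\PP^3$ it recovers the bounds on $c_3$ from \cite{Ha3,OS,Sc} and the list of Chern classes in \cite[Main Theorem (a)]{AJO}. We know of no earlier complete answer for $n\ge4$. Item (3) says that a component with rational maps to both $\calg(P)$ and $\calh(\tilde P)$, which is what \cite{JM} calls a modular Serre correspondence, exists for every positive twist of a semistable class.

The strictly semistable pairs at a wall form a closed subset $\Sigma$ of a product of three Hilbert schemes. The loci $\cals_W^\pm$ lie over subsets $\Sigma^\pm\subset\Sigma$ where an $\Ext^1$ group is non-zero, and the main task is to show that these subsets are 1-connected or empty. Degeneration to the lexicographic point was used to prove connectedness by Hartshorne \cite{Ha1} and Pardue \cite{Pa}, and by Fumasoli \cite{Fu} for loci defined by cohomology. The use of additive group actions to control fundamental groups goes back to Horrocks \cite{Ho}, and Gotzmann \cite{Go2} proved that Hilbert schemes of curves are simply connected. We use additive actions generated by differential operators of higher order. The key step is to lift these operators to a non-split extension.

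\bigskip

The paper is organized as follows. In Section \ref{sec:pairs} we list the walls, and in Section \ref{sec:moduli} we describe the moduli spaces on the two sides of a wall. Section \ref{sec:flows} studies the topology of $\Sigma$ and $\Sigma^\pm$. Main Theorem \ref{main1} is proved in Section \ref{sec:wallx} and Main Theorem \ref{main2} in Section \ref{sec:existence}. Section \ref{sec:ex} contains examples.

\section{Coherent pairs}\label{sec:pairs}

In this section, we fix notation and describe the walls in terms of Hilbert polynomials. Polynomials are ordered by their values at $t\gg0$. We put $S=\C[x_0,\dots,x_n]$ and order its monomials lexicographically, with $x_0>\dots>x_n$.

\subsection{Basic facts about Hilbert polynomials}
Write $Q_Z$ for the Hilbert polynomial of a subscheme $Z$, and set $\lambda_k(t)=\binom{t+k}{k}$. A polynomial is \emph{admissible} if it equals $Q_Z$ for a subscheme $Z$ of some projective space. We use the following classical facts; see \cite{Ha1,Go1,RS}.

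A polynomial $Q$ is admissible if and only if
\begin{equation}\label{eq:gotzmann}
Q(t)=\sum_{j=1}^r\lambda_{k_j}(t-j+1),\qquad k_1\ge\dots\ge k_r\ge0,\quad r\ge0.
\end{equation}
If moreover $\deg Q<n$, the Hilbert scheme $\calh(Q)$ of $\PP^n$ contains the \emph{lexicographic subscheme}, whose ideal is spanned in each large degree by the largest monomials. For $Q\neq0$ of degree $k$, put $i=n-k-1$. The saturated lexicographic ideal then has the form
\begin{equation}\label{eq:lex}
(x_0,\dots,x_{i-1})+x_i^\nu J.
\end{equation}
Here $\nu\ge1$ is the number of terms of degree $k$ in \eqref{eq:gotzmann}. The ideal $J$, possibly the unit ideal, is generated by monomials in $x_i,\dots,x_n$ and contains $x_i$ and a power of $x_{i+1}$. In particular, a lexicographic subscheme of codimension at least 2 lies in the hyperplane $x_0=0$.

\begin{lemma}\label{lem:sum}
Let $Q_1$ and $Q_2\ne0$ be admissible, with $\deg Q_1\le\deg Q_2$. Then $Q_1(t-1)+Q_2(t)$ is admissible.
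\end{lemma}

\begin{proof}
By \eqref{eq:gotzmann}, the admissible polynomials of degree $k$ are those of the form $\lambda_k(t)+Q'(t-1)$ with $Q'$ admissible and $\deg Q'\le k$. Write $Q_2$ in this way. It remains to note that $Q_1+Q'$ is admissible, as one sees by taking a disjoint union.
\end{proof}

Every rank 1 torsion-free sheaf on $\PP^n$ is isomorphic to $\cali_A(a)$ for a unique integer $a$, its degree, and a unique subscheme $A$ of codimension at least 2. Its Hilbert polynomial determines $a$ and $Q_A$, and its endomorphisms are scalars.

\begin{definition}
A \emph{splitting} of $P$ is a decomposition $P=P_1+P_2$ with
\[
P_1=P_{\cali_A(a)}\ \le\ P_2=P_{\cali_B(b)},
\]
where $A$ and $B$ have codimension at least 2. Its \emph{gap} is $P_2-P_1$. It is \emph{effective} if $a\ge1$ or $P_1=P_\calo$.
\end{definition}

By \eqref{eq:lex}, a splitting is effective exactly when some torsion-free sheaf with polynomial $P_1$ has a non-zero section.

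\begin{lemma}\label{lem:finite}
For each integer $a_0$, only finitely many splittings of $P$ have $a\ge a_0$.
\end{lemma}

\begin{proof}
Since $a\le b$ and $a+b=c$, we may fix $a$ and $b$. Then $Q_A(t+a)+Q_B(t+b)$ is fixed. Suppose that the terms of degree greater than $k$ in the expansions \eqref{eq:gotzmann} of $Q_A$ and $Q_B$ are known. The coefficient of $t^k$ then determines the total number of terms of degree $k$. The claim follows by descending induction on $k$.
\end{proof}

\subsection{Critical values (walls) for a rank 2 class}
A pair $(E,s)$ is \emph{$\delta$-semistable} if every non-zero proper subsheaf $F$ satisfies
\[
\frac{P_F+\epsilon\,\delta}{\operatorname{rk}F}\le\frac{P+\delta}{2},
\]
where $\epsilon=1$ if $s\in H^0(F)$ and $\epsilon=0$ otherwise. It is \emph{$\delta$-stable} if these inequalities are strict. A \emph{wall} is a value $\delta>0$ for which some pair is semistable but not stable.

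Let $F_s$ be the saturation of $\calo\cdot s$ in $E$, so that $(E,s)$ is saturated exactly when $F_s=\calo$. Only saturated subsheaves $F$ of rank 1 need to be tested. Thus semistability means that
\begin{equation}\label{eq:ss}
2P_F-P\ \le\ \delta\ \le\ P-2P_{F_s}\qquad\text{for all such }F,
\end{equation}
and stability means that both inequalities are strict.

\begin{proposition}\label{prop:walls}
The walls are the positive gaps of the effective splittings of $P$. There are finitely many, and semistability is constant on each chamber. Let $W=P_2-P_1$ be a wall.
\begin{enumerate}
\item A pair is $W$-semistable if and only if $P_{F_s}\le P_1$ and $P_F\le P_2$ for all rank 1 subsheaves $F$. It is semistable just above $W$ if and only if, in addition, the first inequality is strict. It is semistable just below $W$ if and only if, in addition, the second one is always strict.
\item A pair is semistable for $0<\delta<W_G$ if and only if $E$ is semistable and $P_{F_s}<P/2$.
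\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the upper bound in \eqref{eq:ss} is positive. It is then the gap of the effective splitting $P=P_{F_s}+P_{E/F_s}$. If a lower bound $2P_F-P$ is also positive, then $F\ne F_s$, so $s$ gives a non-zero section of $E/F$. Hence this bound is the gap of the effective splitting $P=P_{E/F}+P_F$.

Conversely, take an effective splitting with positive gap $W$, and choose $A$ with a section $0\ne s\in H^0(\cali_A(a))$. The pair $(\cali_A(a)\oplus\cali_B(b),(s,0))$ is strictly $W$-semistable. All the assertions now follow from \eqref{eq:ss} and Lemma \ref{lem:finite}.
\end{proof}

\section{Moduli spaces of coherent pairs}\label{sec:moduli}

In this section, we recall the moduli spaces and describe the loci that are contracted at a wall, following the picture in \cite[Section 4.1]{JM}.

\begin{theorem}[{\cite[Theorem 3.8]{Wa}, \cite[Theorem 1.1]{Lin}}]
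The functor of flat families of $\delta$-semistable pairs with Hilbert polynomial $P$ is corepresented by a projective scheme $\cals^\delta(P)$. Its closed points are the S-equivalence classes of $\delta$-semistable pairs.
\end{theorem}

Fix a wall $W=P_2-P_1$, with associated data $a,b,Q_A,Q_B$. Denote by $\cals_W$, $\cals_{W^+}$ and $\cals_{W^-}$ the moduli spaces at $W$, just above $W$ and just below $W$. Proposition \ref{prop:walls} gives morphisms
\[
\cals_{W^-}\overset{\Phi^-}{\lra}\cals_W\overset{\Phi^+}{\longleftarrow}\cals_{W^+}.
\]
Regard $|\calo(a)|$ as the Hilbert scheme of hypersurfaces of degree $a$; it is a point when $a=0$. Define
\[
\Sigma=\{(Z,A,B)\in|\calo(a)|\times\calh(Q_A)\times\calh(Q_B)\mid A\subset Z\}.
\]
At a point of $\Sigma$ we write $L=\cali_A(a)$ and $L'=\cali_B(b)$, and we let $f\in H^0(L)$ be an equation of $Z$. Sending this point to $(L,f)\oplus(L',0)$ defines an injective morphism $\Sigma\to\cals_W$, whose image is the strictly semistable locus. Since $\Sigma$ is projective, we may identify it topologically with this image. Put
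\begin{align*}
\Sigma^-&=\{(Z,A,B)\in\Sigma\mid\Ext^1(L',L)\ne0\},\\
\Sigma^+&=\{(Z,A,B)\in\Sigma\mid\Ext^1(L/\calo f,L')\ne0\},
\end{align*}
and $\cals_W^\pm=(\Phi^\pm)^{-1}(\Sigma)$. Since $P_2>P_1$ and $L/\calo f$ is a torsion sheaf, we have at every point of $\Sigma$
\begin{equation}\label{eq:nohom}
\Hom(L',L)=0,\qquad\Hom(L/\calo f,L')=0.
\end{equation}

\begin{proposition}\label{prop:fibres}
\leavevmode
\begin{enumerate}
\item The maps $\Phi^\pm$ are bijective over $\cals_W\setminus\Sigma$. Over a point of $\Sigma$, the fibres of $\Phi^-$ and $\Phi^+$ are homeomorphic to $\PP\Ext^1(L',L)$ and $\PP\Ext^1(L/\calo f,L')$. In particular, $\Sigma^\pm=\Sigma\cap\im\Phi^\pm$ is Zariski closed.
\item If $a\ge1$, then $\Sigma^+\ne\emptyset$ and $W$ is not the largest wall. If $a=0$, then $W=P-2P_\calo$ is the largest wall, $\cals_W=\Sigma$, and no pair is semistable above $W$.
\end{enumerate}
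\end{proposition}

\begin{proof}
A $W$-stable pair is stable on both sides of $W$, which gives the first assertion.

By Proposition \ref{prop:walls}, a pair in $\cals_W^-$ has $P_{F_s}=P_1$. It is therefore an extension $0\to L\to E\to L'\to0$ with $s=f$. In any such extension, a saturated rank 1 subsheaf other than $L$ injects into $L'$, and it has polynomial $P_2$ exactly when it splits the sequence. So the pair is semistable below $W$ if and only if the extension does not split.

A pair in $\cals_W^+$ has a subsheaf $L'$ with polynomial $P_2$, namely the maximal destabilizing subsheaf of $E$. Let $(L,f)$ be the quotient pair. Then $E/\calo s$ is an extension of $L/\calo f$ by $L'$, and $(E,s)$ is its pull-back along $L\to L/\calo f$, with the section $(0,f)$. Conversely, every such pull-back is $W$-semistable. It is semistable above $W$ unless $F_s\to L$ is an isomorphism, that is, unless the extension of $L/\calo f$ splits.

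In both cases, two non-zero classes give isomorphic pairs if and only if they are proportional, because $L$ and $L'$ are simple. The universal extension thus gives a continuous bijection from the projective space onto the fibre. This proves (1).

If $a\ge1$, choose $A\subset\{x_0=0\}$ and $B\subset\{x_1=0\}$. The pair $(L\oplus L',(x_0^a,x_1^b))$ has $F_s=\calo$. Hence it lies in $\cals_W^+$, and $P-2P_\calo>W$ is a wall. If $a=0$, then $P_1=P_\calo$, while every pair has $P_{F_s}\ge P_\calo$. This proves (2).
\end{proof}

\section{Additive group actions on the strictly semistable locus}\label{sec:flows}

The goal of this section is to prove that $\Sigma$ and $\Sigma^\pm$ are 1-connected or empty. We use throughout that a complex projective scheme can be triangulated with any finite collection of closed algebraic subsets as subcomplexes.

\subsection{Fixed points and coverings}
Let $X$ be a projective algebraic set. Call a closed algebraic subset $X'\subset X$ \emph{full} if, for every covering space $\tilde X\to X$, the map $\pi_0(\tilde X')\to\pi_0(\tilde X)$ is bijective. Here a tilde denotes the preimage in $\tilde X$. This relation is transitive. If $X'$ is full and $X$ is connected, then $X'$ is connected, and the universal covering shows that $\pi_1(X')\to\pi_1(X)$ is surjective.

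The next lemma is a topological form of a theorem of Horrocks \cite{Ho}. Results of this kind are also due to Carrell and Sommese. We include a proof.

\begin{lemma}\label{lem:horrocks}
Let $D$ be a nilpotent endomorphism of a finite-dimensional vector space $V$. Let $X\subset\PP(V)$ be a closed algebraic subset preserved by $\exp(\tau D)$ for all $\tau\in\C$. Then the fixed locus of this action is full in $X$.
\end{lemma}

\begin{proof}
Put $X_j=X\cap\PP(\ker D^j)$. The fixed locus is $X_1$, so it suffices to show that $X_j$ is full in $X_{j+1}$ for $j\ge1$. Fix a covering of $X_{j+1}$ and lift the action of $\C$ to it. Choose a Hermitian norm on $V$ and an open neighbourhood $N'$ of $X_j$ in $X_{j+1}$ that deformation retracts onto $X_j$. For small $\varepsilon>0$, the neighbourhood
\[
N=\{[v]\in X_{j+1}\mid |D^jv|<\varepsilon|v|\}
\]
of $X_j$ is contained in $N'$.

Let $x=[v]\in X_{j+1}$. Since $D^j\exp(\tau D)v=D^jv$, we have
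\[
T_x:=\{\tau\in\C\mid\tau\cdot x\in N\}=\{\tau\in\C\mid|\exp(\tau D)v|>|D^jv|/\varepsilon\}.
\]
If $D^jv=0$, then $T_x=\C$. Otherwise $\exp(\tau D)v$ is a non-constant polynomial in $\tau$. Then $T_x$ contains the exterior of a disc, and it has no bounded component by the maximum principle. In either case $T_x$ is non-empty and connected.

Attach to a point $\tilde x$ over $x$ the component of $\tilde N$ containing $T_x\cdot\tilde x$. This assignment is locally constant, because a given $\tau\in T_x$ lies in $T_{x'}$ for all $x'$ near $x$. It sends a point of $\tilde N$ to its own component. Hence $\pi_0(\tilde N)\to\pi_0(\tilde X_{j+1})$ is bijective. In the sequence
\[
\pi_0(\tilde X_j)\lra\pi_0(\tilde N)\lra\pi_0(\tilde N')\lra\pi_0(\tilde X_{j+1}),
\]
both compositions of two consecutive maps are therefore bijective. So all three maps are bijective.
\end{proof}

\subsection{Actions defined by differential operators}
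Let $\calh$ be a finite product of non-empty Hilbert schemes of proper subschemes of $\PP^n$. Fix $d\ge1$ such that all the ideal sheaves involved are $d$-regular. We represent a subscheme by the part $I$ of its saturated ideal in degrees at least $d$. The maps $I\mapsto I_d$ embed $\calh$ in a product $\mathbb{G}$ of Grassmannians of $S_d$.

Consider the following degree-preserving operators on $S$:
\[
D_{i,e}=\frac{x_ix_n^e}{(e+1)!}\,\frac{\partial^{e+1}}{\partial x_{i+1}^{e+1}}.
\]
The \emph{allowed} indices are $0\le i\le n-2$ with $e\ge0$, and $(i,e)=(n-1,0)$. The operator $D_{i,e}$ sends a monomial $u$ to a scalar multiple of $u\,x_ix_n^e/x_{i+1}^{e+1}$, which is larger than $u$. So it is nilpotent on each graded piece of $S$.

Fix $i$, and write $D_e=D_{i,e}$. These operators commute with each other and with all the variables except $x_{i+1}$. Moreover,
\begin{equation}\label{eq:comm}
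[D_0,x_{i+1}]=x_i,\qquad[D_e,x_{i+1}]=x_nD_{e-1}\quad(e\ge1).
\end{equation}
Let $\calh^{i,e}\subset\calh$ be the set of tuples whose ideals are all stable under $D_0,\dots,D_{e-1}$. In particular, $\calh^{i,0}=\calh$.

\begin{lemma}\label{lem:action}
For allowed $(i,e)$, the action of $\exp(\tau D_{i,e})$ on $\mathbb{G}$ preserves $\calh^{i,e}$, and its fixed locus there is $\calh^{i,e+1}$. In particular, these sets are Zariski closed.
\end{lemma}

\begin{proof}
Put $g=\exp(\tau D_e)$. It commutes with the $D_j$ and with the variables other than $x_{i+1}$, and
\[
g^{-1}x_{i+1}g=x_{i+1}-\tau[D_e,x_{i+1}].
\]
Let $I$ be stable under $D_0,\dots,D_{e-1}$. By \eqref{eq:comm}, the right-hand side preserves $I$. Hence $gI$ is an ideal, stable under the same operators. It has the Hilbert function of $I$, so by the choice of $d$ it represents a point of the same Hilbert scheme. Finally, $gI=I$ for all $\tau$ if and only if $D_eI\subset I$.
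\end{proof}

\begin{definition}
A closed algebraic subset $X\subset\calh$ is \emph{invariant} if $X\cap\calh^{i,e}$ is preserved by $\exp(\tau D_{i,e})$ for all allowed $(i,e)$ and all $\tau\in\C$.
\end{definition}

\begin{proposition}\label{prop:invariant}
A non-empty invariant subset $X\subset\calh$ is 1-connected and contains the tuple of lexicographic subschemes.
\end{proposition}

\begin{proof}
For a subspace $V\subset S_d$, let $\low(V)$ be the set of \emph{smallest} monomials of its non-zero elements. Fixing these sets in each factor decomposes $\mathbb{G}$ into Schubert cells. Every $\exp(\tau D_{i,e})$ preserves every cell, since it does not change the smallest monomial of a form. Number the cells $C_0,C_1,\dots$ by non-decreasing dimension. Then $C_0$ is the lexicographic point, and each set
\[
X_p=X\cap(C_0\cup\dots\cup C_p)
\]
is closed and invariant.

We claim that, for $p\ge1$, the set $X_{p-1}$ contains a full subset of $X_p$. One of the sets $M=\low(V)$ defining $C_p$ is not an initial segment. So there are consecutive monomials $u'>u$ with $u\in M$ and $u'\notin M$. Consecutive monomials have the form
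\[
u'=w\,x_ix_n^{h},\qquad u=w\,x_{i+1}^{h+1},\qquad w\in\C[x_0,\dots,x_i],\quad i\le n-1.
\]
Take $e=h$ if $i\le n-2$, and $e=0$ if $i=n-1$. Then $D_{i,e}u$ is a non-zero multiple of $u'$. If $v\in V$ has smallest monomial $u$, then $D_{i,e}v$ has smallest monomial $u'$, so it does not lie in $V$. Therefore $C_p\cap\calh^{i,e+1}=\emptyset$. By Lemmas \ref{lem:horrocks} and \ref{lem:action}, applied in the Pl\"ucker--Segre embedding of $\mathbb{G}$, each term of the chain
\[
X_p\supset X_p\cap\calh^{i,1}\supset\dots\supset X_p\cap\calh^{i,e+1}
\]
is full in the preceding one. The last term lies in $X_{p-1}$, which proves the claim.

If $X_{p-1}$ is empty, the claim shows that $X_p$ is empty. Hence $X_0=C_0$. Suppose that $X_{p-1}$ is 1-connected. Every component of $X_p$ meets $X_{p-1}$, so $X_p$ is connected. The surjection from the fundamental group of the full subset onto $\pi_1(X_p)$ factors through $\pi_1(X_{p-1})=1$. So $X_p$ is 1-connected, and we conclude by induction.
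\end{proof}

\subsection{Lifting the operators to extensions}
For $e\ge1$ the actions above are not induced by automorphisms of $\PP^n$, so the invariance of $\Sigma^\pm$ needs an argument. We realize them as automorphisms of a larger algebra.

Fix $i$. Let $R^{(e)}$ be the graded algebra with generators $x_0,\dots,x_n$ in degree 1 and $D_0,\dots,D_{e-1}$ in degree 0. Its relations are \eqref{eq:comm} and the commutation of all other pairs of generators. Thus $R^{(0)}=S$. For allowed $(i,e)$, define a derivation $\theta_e$ of $R^{(e)}$ by
\[
\theta_0(x_{i+1})=x_i,\qquad\theta_e(x_{i+1})=x_nD_{e-1}\quad(e\ge1),
\]
and by $\theta_e=0$ on the other generators. This respects the relations, because $\theta_e(x_{i+1})$ commutes with every generator other than $x_{i+1}$. The derivation preserves degrees and is locally nilpotent. A graded $R^{(e+1)}$-module is the same thing as a graded $R^{(e)}$-module with an operator $D_e$ of degree 0 such that $[D_e,r]=\theta_e(r)$ for all $r\in R^{(e)}$.

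In what follows, $\Hom$ and $\Ext^1$ of graded modules are taken in degree 0.

\begin{lemma}\label{lem:lift}
Let $M$ and $N$ be graded $R^{(e)}$-modules that are finitely generated over $S$. Assume that every $D_j$ acts nilpotently on their graded pieces, and that $\Hom_S(M,N)=0$. Then the map
\[
\Ext^1_{R^{(e)}}(M,N)\lra\Ext^1_S(M,N)
\]
is injective, and its source is non-zero whenever its target is.
\end{lemma}

\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. Put $R=R^{(e-1)}$, $D=D_{e-1}$ and $\theta=\theta_{e-1}$. An extension of graded $R$-modules is given by an action on $N\oplus M$ of the form
\[
r\longmapsto\begin{pmatrix}r&\gamma(r)\\0&r\end{pmatrix},\qquad\gamma(rr')=r\gamma(r')+\gamma(r)r'.
\]
It splits if and only if $\gamma=\gamma_h$ for a linear map $h:M\to N$ of degree 0, where $\gamma_h(r)=rh-hr$. Define
\[
(\nabla\gamma)(r)=D\gamma(r)-\gamma(r)D-\gamma(\theta r).
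\]
Using $[D,r]=\theta r$ on $M$ and $N$, one checks that $\nabla\gamma$ is again a cocycle and that $\nabla\gamma_h=\gamma_{Dh-hD}$. So $\nabla$ acts on $\Ext^1_R(M,N)$.

The operator $\left(\begin{smallmatrix}D&h\\0&D\end{smallmatrix}\right)$ makes the extension into an $R^{(e)}$-module if and only if $\nabla\gamma=\gamma_h$. Hence the image of $\Ext^1_{R^{(e)}}(M,N)\to\Ext^1_R(M,N)$ is $\ker\nabla$. This map is injective: if $\gamma=0$, then $h$ is $R$-linear, so $h=0$. It remains to show that $\nabla$ is locally nilpotent on $\Ext^1_R(M,N)$, since its kernel is then non-zero whenever this group is.

Choose $q$ such that $M$ has generators and relations over $S$ in degrees at most $q$. On linear maps $\gamma$, the operator $\nabla$ is a sum of three commuting operators: left multiplication by $D$, right multiplication by $-D$, and precomposition with $-\theta$. Now $D$ is nilpotent on $M_{\le q}$ and $N_{\le q+1}$, and $\theta$ is locally nilpotent. So for $p\gg0$ all the maps $(\nabla^p\gamma)(x_k)$ vanish on $M_{\le q}$. In the extension defined by $\nabla^p\gamma$, the obvious lifts of the generators of $M$ then satisfy the relations of $M$. This extension therefore splits over $S$. By induction, it splits over $R$.
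\end{proof}

\begin{theorem}\label{thm:sigma}
At every wall, $\Sigma$ is 1-connected, and each of $\Sigma^\pm$ is empty or 1-connected. If $\Sigma^-\ne\emptyset$, then $\Ext^1(\cali_B(b),\cali_A(a))\ne0$ for the lexicographic subschemes $A$ and $B$.
\end{theorem}

\begin{proof}
The set $\Sigma$ is non-empty because the splitting is effective. By Proposition \ref{prop:invariant}, it suffices to show that the three closed sets are invariant in $\calh=|\calo(a)|\times\calh(Q_A)\times\calh(Q_B)$. This is clear for $\Sigma$, which is defined by the inclusion $I_Z\subset I_A$.

At a point of $\Sigma$, consider the graded modules
\[
I_A(a)_{\ge d},\qquad I_B(b)_{\ge d},\qquad(I_A/I_Z)(a)_{\ge d}.
\]
They are obtained by applying $\bigoplus_{j\ge d}H^0(-\otimes\calo(j))$ to $L$, $L'$ and $L/\calo f$. We have $H^1(L(j))=H^1(L'(j))=0$ for $j\ge d$. Hence this functor and sheafification identify the groups $\Hom$ and $\Ext^1$ with target $L$ or $L'$ with the corresponding groups of graded $S$-modules. So each of $\Sigma^\pm$ is defined by a condition $\Ext^1_S(M,N)\ne0$, where $M$ and $N$ are two of the three modules. By \eqref{eq:nohom}, $\Hom_S(M,N)=0$ everywhere on $\Sigma$.

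Take a point of $\Sigma^\pm\cap\calh^{i,e}$. There $M$ and $N$ are $R^{(e)}$-modules, and Lemma \ref{lem:lift} gives $\Ext^1_{R^{(e)}}(M,N)\ne0$. Let $M'$ and $N'$ be the modules at the image of this point under $g=\exp(\tau D_e)$. The bijections $g:M\to M'$ and $g:N\to N'$ satisfy $g(rv)=\sigma(r)g(v)$, where $\sigma=\exp(\tau\theta_e)$ is a graded automorphism of $R^{(e)}$. Twisting by $\sigma$ is an autoequivalence of the category of graded modules. Therefore $\Ext^1_{R^{(e)}}(M',N')\ne0$. The injectivity in Lemma \ref{lem:lift} now gives $\Ext^1_S(M',N')\ne0$, as required.
\end{proof}

\section{Wall-crossings at all critical values}\label{sec:wallx}

We now prove Main Theorem \ref{main1}, starting at the collapsing wall and letting $\delta$ decrease. We need the following special case of Smale's mapping theorem.

\begin{lemma}[\cite{Sm}]\label{lem:smale}
A surjective morphism of complex projective schemes with connected fibres is bijective on $\pi_0$ and surjective on $\pi_1$. If its fibres are 1-connected, it is also bijective on $\pi_1$.
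\end{lemma}

\begin{theorem}\label{thm:pairs}
If $P$ has no wall, every $\cals^\delta(P)$ is empty. Otherwise the following hold.
\begin{enumerate}
\item $\cals^\delta(P)$ is 1-connected for $W_G\le\delta\le W_\emptyset$, and empty for $\delta>W_\emptyset$.
\item For $0<\delta<W_G$, the space $\cals^\delta(P)$ is 1-connected if the set $\Sigma^-$ at $W_G$ is non-empty, and it is empty otherwise.
\item At every wall, each of $\cals_W^\pm$ is empty or 1-connected.
\end{enumerate}
\end{theorem}

\begin{proof}
A semistable pair yields the wall $P-2P_{F_s}$, which gives the first assertion. Item (3) follows from Proposition \ref{prop:fibres}, Theorem \ref{thm:sigma} and Lemma \ref{lem:smale}.

Fix a wall $W$ and put $Y^\pm=\im\Phi^\pm$. By Proposition \ref{prop:fibres},
\[
\cals_W=Y^\pm\cup\Sigma,\qquad Y^\pm\cap\Sigma=\Sigma^\pm,
\]
and the fibres of $\cals_{W^\pm}\to Y^\pm$ are projective spaces. By Lemma \ref{lem:smale}, $\cals_{W^\pm}$ is 1-connected if and only if $Y^\pm$ is. We draw two conclusions.
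\begin{itemize}
\item[(a)] Suppose that $\Sigma^\pm\ne\emptyset$ for one of the signs. Then $\cals_W$ is obtained from $Y^\pm$ by attaching a 1-connected complex along a 1-connected subcomplex. This changes neither $\pi_0$ nor, by van Kampen's theorem, $\pi_1$. So $\cals_{W^\pm}$ is 1-connected if and only if $\cals_W$ is.
\item[(b)] Suppose that $\Sigma^-=\emptyset$ and that $\cals_W$ is connected. Then $\cals_W$ is the disjoint union of the closed sets $Y^-$ and $\Sigma\ne\emptyset$. So $\cals_{W^-}$ is empty.
\end{itemize}

At the largest wall, $\cals_W=\Sigma$ is 1-connected, and there are no semistable pairs above it. Suppose that $\cals_W$ is 1-connected at some wall $W$. By (a) and (b), $\cals_{W^-}$ is 1-connected if $\Sigma^-\neq\emptyset$, and empty otherwise. If there is a next wall $W'<W$, then its set $\Sigma^+$ is non-empty by Proposition \ref{prop:fibres}(2). Hence $\cals_{W'^+}=\cals_{W^-}$ is non-empty, and thus 1-connected. By (a), so is $\cals_{W'}$. Items (1) and (2) follow by descending induction.
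\end{proof}

By Proposition \ref{prop:walls}(2), forgetting the section defines a morphism
\[
\Psi:\cals^\delta(P)\lra\calg(P),\qquad0<\delta<W_G.
\]

\begin{theorem}\label{thm:gieseker}
Suppose that $\calg(P)\ne\emptyset$. After replacing $P(t)$ by $P(t+j)$ with $j\gg0$, the morphism $\Psi$ is surjective with connected fibres. Consequently, $\calg(P)$ is 1-connected.
\end{theorem}

\begin{proof}
Twisting does not change $\calg(P)$. By boundedness, we may assume that $c\ge1$, that all semistable sheaves with polynomial $P$ are globally generated, and that $H^1$ vanishes for all rank 1 torsion-free sheaves with polynomial $P/2$.

A semistable sheaf $E$ is locally free outside codimension 2, and on this open set a general section $s$ vanishes in codimension at least 2. Hence $F_s=\calo$, and $(E,s)$ is semistable for $0<\delta<W_G$. So $\Psi$ is surjective.

The fibre over a stable sheaf $E$ is the image of $\PP H^0(E)$. The fibre over a class $[L_1\oplus L_2]$ consists of the semistable pairs whose sheaf is an extension of $L_2$ by $L_1$, or of $L_1$ by $L_2$. Extensions of either kind, together with a section, are parameterized by a vector bundle over the corresponding space $\Ext^1$. Semistability is an open condition, so each kind gives a connected subset of the fibre. Both subsets contain $L_1\oplus L_2$ with a general section, so the fibre is connected. Now apply Theorem \ref{thm:pairs} and Lemma \ref{lem:smale}.
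\end{proof}

When $c$ is odd, the fibres of $\Psi$ are the spaces $\PP H^0(E)$, whatever the twist. This gives the following extension of the connectedness of a Brill--Noether locus, proved in \cite{ABJR} for $n=3$ and $c=c_2=1$.

\begin{corollary}
If $c$ is odd, the locus $\{E\in\calg(P)\mid H^0(E)\ne0\}$ is empty or 1-connected.
\end{corollary}

\section{The Gieseker chamber}\label{sec:existence}

This section proves Main Theorem \ref{main2}. We first construct the sheaves. We then use the smallest wall to show that no other Hilbert polynomials occur.

\subsection{Construction of semistable sheaves}

\begin{proposition}\label{prop:sufficient}
Let $P$ be one of the polynomials listed in Main Theorem \ref{main2}(2). There is a semistable sheaf $E$ with $P_E=P$ such that, for every $j\ge1$, the sheaf $E(j)$ has a non-zero section with torsion-free cokernel.
\end{proposition}

\begin{proof}
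For $P=2P_\calo$, take $E=\calo^{\oplus2}$ and $s=(x_0^j,x_1^j)$. Otherwise put $k=\dim\Lambda$, $i=n-k-1$ and $\Pi=\{x_0=\dots=x_{i-1}=0\}\simeq\PP^{k+1}$. We may take $Y$ lexicographic. By \eqref{eq:lex}, $Y$ lies in $\Pi$, and its ideal there is $x_i^\nu J$, where $J$ contains $x_i$ and vanishes in codimension at least 2 on $\Pi$. If $\dim Y=k$, then $\nu\ge1$. If $\dim Y=k-1$, then $\nu=0$ and $J\subset(x_i,x_{i+1})$. Choose a form $f$ of degree $\nu+1$ on $\Pi$ as follows:
\begin{itemize}
\item $f=x_n$, if $k\ge1$ and $\nu=0$;
\item $f=x_ix_n^\nu+x_{i+1}^{\nu+1}$, if $k\ge1$ and $\nu\ge1$;
\item $f$ with distinct roots, if $k=0$, in which case $\nu\ge1$.
\end{itemize}
In all cases $fJ\subset(x_i,x_{i+1})$. Define
\[
T=\big((x_i,x_{i+1})\calo_\Pi/fJ\calo_\Pi\big)(1),\qquad
E=\ker\big(\calo^{\oplus2}\xrightarrow{(x_i,x_{i+1})}T\big).
\]
The Koszul complex and the isomorphism $fJ\calo_\Pi(1)\simeq\cali_{Y/\Pi}$ give
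\[
P_T=\big(2\lambda_{k+1}(t)-\lambda_{k+1}(t-1)\big)-\big(\lambda_{k+1}(t)-Q_Y\big)=\lambda_k+Q_Y.
\]
Hence $P_E=P$.

A saturated rank 1 subsheaf of $E$ has the form $E\cap G$, where $G\simeq\calo(-p)$ is saturated in $\calo^{\oplus2}$ and $p\ge0$. If $p\ge1$ it does not destabilize $E$, because $c\ge-1$. If $p=0$, the image $T'\subset T$ of $G$ is generated by a non-zero linear form $u$ in $x_i,x_{i+1}$, and we must check that $P_{T'}\ge P_T/2$. For $k\ge1$, the form $u$ does not divide $f$. So $T'$ and $T$ agree at the generic points of $\{f=0\}$, and their polynomials have the same leading term. For $k=0$, the length of $T'$ is at least $\nu\ge(\nu+1)/2$. Thus $E$ is semistable.

Put $y=x_0$ if $i\ge1$. Put $y=x_n$ if $i=0$, in which case $\nu=0$ and $f=x_n$. Then $(y,0)$ and $(x_{i+1},-x_i)$ are sections of $E(1)$. Hence
\[
s=(x_{i+1}^j+y^j,\,-x_ix_{i+1}^{j-1})
\]
is a section of $E(j)$. Its entries are coprime, so its cokernel in $\calo(j)^{\oplus2}$ is torsion-free. The same is then true in $E(j)$.
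\end{proof}

\subsection{The smallest wall}

\begin{proposition}\label{prop:necessary}
If $c\in\{-1,0\}$ and $\calg(P)\ne\emptyset$, then $P$ is one of the polynomials listed in Main Theorem \ref{main2}(2).
\end{proposition}

\begin{proof}
We first observe the following.
\begin{itemize}
\item[$(*)$] The conclusion holds if $2P_\calo-P=Q_1+Q_2$, where $Q_1$ and $Q_2$ are non-zero admissible polynomials of the same degree $k\le n-2$.
\end{itemize}
Indeed, write $Q_1=\lambda_k+Q'(t-1)$. By Lemma \ref{lem:sum}, we can take $Q_Y=Q'(t-1)+Q_2$.

Any saturated rank 1 subsheaf of a sheaf with polynomial $P$ gives a splitting. By Lemma \ref{lem:finite}, there is a splitting $P=P_1+P_2$ with minimal gap. If this gap is zero, then $P=2P_\calo$ or $(*)$ applies. Assume from now on that it is positive.

Every non-split extension of $\cali_B(b)$ by $\cali_A(a)$, with polynomials $P_2$ and $P_1$, is semistable. Indeed, its rank 1 subsheaves have polynomial less than $P_2$, so a destabilizing one would give a smaller gap. Moreover, a non-split extension exists when $A$ and $B$ are lexicographic. To see this, twist $P$ until the splitting is effective and $\Psi$ is surjective. The gap is then $W_G$, and the chamber below it is non-empty. Now apply Theorems \ref{thm:pairs}(2) and \ref{thm:sigma}.

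Put $m=b-a\ge0$ and twist by $\calo(-a)$. There is an exact sequence
\begin{multline}\label{eq:les}
H^0(\calo(-m))\lra\Hom(\cali_B(m),\calo_A)\\
\lra\Ext^1(\cali_B(m),\cali_A)\lra\Ext^1(\cali_B(m),\calo).
\end{multline}
Its last term vanishes unless $B$ has codimension exactly 2. A map $\phi:\cali_B(m)\to\calo_A$ yields the extension $E_\phi=\calo\times_{\calo_A}\cali_B(m)$. Projecting to $\calo$, we get
\begin{equation}\label{eq:ephi}
0\lra\ker\phi\lra E_\phi\lra\cali_{A'}\lra0,\qquad\calo_{A'}=\coker\phi.
\end{equation}

\smallskip
$\bullet$ \textbf{The case $m\ge1$.} A non-zero $\phi$ would give a non-split extension destabilized by $\ker\phi$, which has degree $m$. Therefore
\begin{equation}\label{eq:vanish}
\Hom(\cali_B(m),\calo_A)=0\qquad\text{for all }A\in\calh(Q_A),\ B\in\calh(Q_B).
\end{equation}
Take $A$ and $B$ lexicographic, and let $E$ be a non-split extension. By \eqref{eq:les}, its push-out $0\to\calo\to E'\to\cali_B(m)\to0$ does not split. In particular, $B$ has codimension 2.

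Suppose that $m\ge2$. Since $H^1(\calo(1-m))=0$, the map $x_0:\calo(m-1)\to\cali_B(m)$ lifts to $E'$. The saturation $F$ of the lift embeds in $\cali_B(m)$, so it has degree $m-1$ or $m$. In the latter case $\cali_B(m)/F$ has codimension at least 2, so the restriction $\Ext^1(\cali_B(m),\calo)\to\Ext^1(F,\calo)$ is injective. This is impossible, because it kills the class of $E'$. Since $E'/E=\calo_A$, it follows that $F\cap E$ is a saturated subsheaf of $E$ of degree $m-1$, with quotient of degree 1. This gives a splitting with a smaller gap, a contradiction.

So $m=1$. In the hyperplane $H=\{x_0=0\}$, the ideal of $B$ is $x_1^\nu J$ with $\nu\ge1$. If $A\ne\emptyset$, move $A$ by an automorphism of $H$ so that it contains a point $q$ outside the zero locus of $J$. Choose a form $g$ of degree $\nu-1$ with $g(q)\ne0$. The composition
\[
\cali_B(1)\lra\cali_{B/H}(1)\xrightarrow{\ g/x_1^\nu\ }\calo_H\lra\calo_A
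\]
is non-zero at $q$, contradicting \eqref{eq:vanish}. Hence $A=\emptyset$. Undoing the twist, we get $P=P_{\calo(-1)}+P_{\cali_B}$. This has the required form, with $\Lambda$ a hyperplane and $Y=B$.

\smallskip
$\bullet$ \textbf{The case $m=0$.} Here $a=b=0$ and $Q_A>Q_B$. Take $A$ and $B$ lexicographic, and put $k=\dim A$ and $i=n-k-1$. By $(*)$, we may assume that $B$ is empty or has dimension less than $k$. The last term of \eqref{eq:les} then vanishes. So there is a map $\phi:\cali_B\to\calo_A$ that is not a multiple of the natural one.

The support of $A$ is the linear space $\Lambda=\{x_0=\dots=x_i=0\}$. At its generic point $\eta$, the map $\phi$ is multiplication by an element $\phi_\eta\in\calo_{A,\eta}$.

Suppose first that $\phi_\eta-z$ is not a unit for some $z\in\C$. Subtracting a multiple of the natural map, we may take $z=0$. Then $A'$ in \eqref{eq:ephi} has dimension $k$. Write $\ker\phi=\cali_{B'}$. Since $E_\phi$ is semistable, $Q_{B'}\ge Q_{A'}$. The sum $Q_{A'}+Q_{B'}=Q_A+Q_B$ has degree $k$, so $B'$ also has dimension $k$, and $(*)$ applies.

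Suppose now that $\phi_\eta-z$ is a unit for all $z\in\C$. Then $\phi_\eta$ restricts to a non-constant rational function on $\Lambda$, which is regular outside $B$. This forces $k\ge1$ and $\dim B=k-1$. By \eqref{eq:lex}, $x_i$ is then a section of $\cali_B(1)$. Let $\nu$ be the multiplicity of $A$, and let $C\subset A$ be defined by $(x_0,\dots,x_{i-1},x_i^\nu)$. It is a hypersurface in $\PP^{k+1}$ that agrees with $A$ at $\eta$. Since $k\geq1$, the section $\phi(x_i)|_C$ of $\calo_C(1)$ is a linear form in $x_i,\dots,x_n$. It vanishes on $\Lambda$, so it equals $zx_i$ for some $z\in\C$. Thus $x_i(\phi_\eta-z)=0$ in $\calo_{A,\eta}$. As $\phi_\eta-z$ is a unit, $x_i$ is zero there, which means that $\nu=1$.

It follows that $Q_A=\lambda_k+Q'(t-1)$ with $Q'$ admissible and $\deg Q'\le k-1$. By Lemma \ref{lem:sum}, $Q'(t-1)+Q_B=Q_Y$ for a subscheme $Y$ of dimension $k-1$. Hence $P=P_{\cali_\Lambda}+P_{\cali_Y}$.
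\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Item (2) consists of Propositions \ref{prop:sufficient} and \ref{prop:necessary}. A polynomial with $c\ge1$ is the twist by some $j\ge1$ of one with $c\in\{-1,0\}$. So these propositions and \eqref{eq:ss} also give (3).

By Theorem \ref{thm:pairs}, semistable pairs exist if and only if there is a wall. By Proposition \ref{prop:fibres}(2), this happens if and only if $P$ has a splitting with $P_1=P_\calo$ and positive gap. That means $P=P_\calo+P_{\cali_Y(c)}$ with $c\ge1$, in which case $Q_Y=\tilde P$. The rest of (1) follows from Theorem \ref{thm:pairs}, Proposition \ref{prop:walls}(2) and item (3).
\end{proof}

\section{Some examples on $\PP^3$ and $\PP^4$}\label{sec:ex}

\begin{example}
On $\PP^3$, consider the Chern character $(2,0,-3,4)$ twisted by $\calo(1)$. Apart from $W_\emptyset$, the walls have $a=b=1$ and $Q_A+Q_B=3t+2$. The possibilities are $Q_B=0,\,1,\,2,\,t+1$, as found in \cite[Section 6.3]{JM}. The last wall is not defined by a 0-dimensional scheme. The moduli spaces at all five walls, and in the five chambers below $W_\emptyset$, are 1-connected.
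\end{example}

\begin{example}
On $\PP^3$, consider the Chern character $(2,0,0,-1)$ twisted by $\calo(1)$. The smallest wall is $W_G=1$, with $L=\cali_q(1)$ for a point $q$ and $L'=\calo(1)$. Here $\Ext^1(L',L)=H^1(\cali_q)=0$, so $\Sigma^-$ is empty. The entire moduli space disappears at $W_G$, in agreement with Main Theorem \ref{main2}(2).
\end{example}

\begin{example}
On $\PP^4$, take $c=-1$. Then $\Lambda$ is a hyperplane and $Y$ has dimension 2. Suppose that the expansion \eqref{eq:gotzmann} of $Q_Y$ has $\alpha$, $\beta$ and $\gamma$ terms of degrees 2, 1 and 0. Computing the Chern classes of $\calo(-1)\oplus\cali_Y$, we find that stable rank 2 sheaves with $c_1=-1$ exist exactly for
\[
c_2=\alpha,\qquad c_3=\alpha^2-2\beta,\qquad
c_4=\alpha^2(\alpha+1)-\beta(6\alpha+3\beta+4)+6\gamma,
\]
with integers $\alpha\ge1$ and $\beta,\gamma\ge0$. Each of these moduli spaces is 1-connected.
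\end{example}

\end{document}
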